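\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{hyp*}{Hyp(T)}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qp}{\Q_p}
\newcommand{\Zp}{\Z_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Tb}{\overline{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\SL}{\mathrm{SL}}
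\newcommand{\ord}{\mathrm{ord}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\Fk}{F^{\mathrm{Kum}}}
\newcommand{\Hyp}{\mathrm{Hyp(T)}}

\title{Upper bounds for Selmer groups from Ribet's implication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ribet's method shows that a zero of a $p$-adic $L$-function forces a Selmer group to be non-zero. The opposite bound normally needs an Euler system or a class number formula. We prove that the first statement, for all tame twists, implies the second: away from trivial zeros, the characteristic ideal divides the $p$-adic $L$-function. If the latter is not divisible by the uniformiser, the two agree there, multiplicities included. This holds for families of Galois representations of any rank over any number field, under a hypothesis on the Galois image. We illustrate a variant of the method with characters of CM fields.
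\end{abstract}

\maketitle

\section{Introduction}
Let $F$ be a number field, $p$ an odd prime, and $\cO$ the ring of integers of a finite extension of $\Qp$, with uniformiser $\varpi$ and residue field $k$. Put $R=\cO[[t_1,\dots,t_d]]$ with $d\geq 1$. A \emph{point} of $R$ is a continuous $\cO$-algebra map $\kappa:R\to\overline{\Q}_p$. Let $\T$ be a free $R$-module of finite rank with a continuous action of $G_F$, unramified outside a finite set $S$ containing the places above $p$ and $\infty$. We give $\T$ local conditions in the style of Greenberg, of the ranks for which a main conjecture is expected (see Section \ref{secsc}). One may think of a Hida family, or of a character over the $\Zp^3$-extension of an imaginary biquadratic field as in Lamplugh's paper \cite{La}.

For a squarefree ideal $\fn$ prime to $S$, let $G(\fn)$ be the Galois group of the maximal abelian $p$-extension of $F$ unramified outside $\fn$. The Selmer complex of $\T\otimes\cO[G(\fn)]$, with no condition at $\fn$, is given by a square matrix. We call its determinant $D_{\fn}\in R[G(\fn)]$. For a point $\kappa$ and a character $\chi$ of $G(\fn)$, the value $D_{\fn}(\kappa,\chi)$ vanishes exactly when the Selmer group $\Sel_{\fn}(\kappa,\chi)$ of the corresponding $\overline{\Q}_p$-representation is non-zero. The augmentation $D\in R$ of $D_{(1)}$ generates the characteristic ideal of the dual Selmer group $X$ of the family, and is zero if $X$ is not torsion.

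By a \emph{tame system} we mean a collection $L_{\fn}\in R[G(\fn)]$ such that, for each prime $\fl\nmid\fn$ outside $S$, the image of $L_{\fn\fl}$ in $R[G(\fn)]$ is a unit times $P_{\fl}L_{\fn}$. Here $P_{\fl}$ is the Euler factor at $\fl$. This is the form in which $p$-adic $L$-functions are usually constructed: $L_{\fn}$ interpolates twisted $L$-values with the Euler factors at $\fn$ removed. Let $L\in R$ be the augmentation of $L_{(1)}$. The main conjecture asserts that $(D)=(L)$.

Given $0\neq f\in R$, we say that a tame system satisfies \emph{Ribet's implication outside $f$} if
\begin{equation}\label{rib}
L_{\fn}(\kappa,\chi)=0\quad\Longrightarrow\quad\Sel_{\fn}(\kappa,\chi)\neq0
\end{equation}
for all $\fn$, all $\chi$ and all points $\kappa$ with $f(\kappa)\neq0$. This is the qualitative lower bound that one expects from Eisenstein congruences, following \cite{Ri}. It involves no multiplicities and is unchanged if the periods are rescaled. The purpose of this paper is to show that it implies the \emph{upper} bound for $X$.

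Write $\Tb$ for the residual representation of $\T$. Let $\Fk$ be the field generated by all $p$-power roots of all elements of $F$, and let $\Omega$ be the composite of $\Fk$ with the field cut out by $\T$.

\begin{hyp*}
(i) $\Tb$ is absolutely irreducible and is neither $k$ nor $k(1)$. (ii) $H^1(\Gal(\Omega/F),\Tb)=H^1(\Gal(\Omega/F),\Tb^*(1))=0$. (iii) There is $\tau\in G_{\Fk}$ with $\T/(\tau-1)\T\cong R$. (iv) For every $0\neq a\in R$, the element $\tau$ is a limit of elements $\tau'\in G_{\Fk}$ for which $\det(1-\tau'\mid\T)$ is squarefree and coprime to $a$.
\end{hyp*}

A prime of $R$ is \emph{exceptional} if the representation acquires extra local invariants there at some place in $S$; see Section \ref{secexc}. These primes account for trivial zeros. Often no prime of height one is exceptional.

\begin{theorem}\label{thm1}
Assume $\Hyp$, and let $(L_{\fn})$ be a tame system satisfying Ribet's implication outside $f$. Then for every non-exceptional height one prime $\fq$ of $R$,
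$$
\ord_{\fq}D\leq\ord_{\fq}L .
$$
Equality holds if $\varpi\nmid L$ and $f\notin\fq$.
\end{theorem}

The prime $\fq=(\varpi)$ is allowed, and $X$ is not assumed to be torsion. In particular \eqref{rib} implies its own converse.

\begin{corollary}\label{cor1}
Under the same assumptions, if $\kappa$ is a non-exceptional point with $L(\kappa)\neq0$, then $\Sel_{(1)}(\kappa,1)=0$.
\end{corollary}

Lower bounds are sometimes available over extension fields rather than for individual twists. Theorem \ref{thm2} is a variant for that situation, and we illustrate it with Hsieh's lower bound for CM fields \cite{Hs,BHTY}.

\begin{theorem}\label{thmCM}
Let $K$ be a CM field with maximal real subfield $F$ and a $p$-adic CM type $\Sigma$, and suppose that $p\nmid 6h_K^-\mathrm{disc}(F)$. Let $\psi\neq\psi^c$ be a character of $G_K$ of order prime to $p$, which is unramified above $p$ and non-trivial on the decomposition group of each prime in $\Sigma^c$. Then the Katz $p$-adic $L$-function of $\psi$ in $[F:\Q]+1$ variables generates the characteristic ideal of the $\psi$-part of the $\Sigma$-ramified Iwasawa module.
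\end{theorem}

Hsieh obtains equality for certain anticyclotomic characters, and for certain characters coming from imaginary quadratic fields. Over a biquadratic field, Lamplugh uses Beilinson--Flach classes to prove the upper bound, up to a congruence ideal, for products of characters of the two imaginary quadratic subfields. His characters may be tamely ramified at $p$, which ours may not.

The proof of Theorem \ref{thm1} runs as follows. We take $\nu$ sequences of auxiliary primes and pass to a limit, in which $L_{\fn}$ and $D_{\fn}$ become power series $L_\infty$ and $D_\infty$ in $\nu$ new variables. Let $H$ be the part of $L_\infty$ which carries the Euler factors. Ribet's implication shows that $H$ divides $D_\infty$. The norm relations force $H$ to vanish to order at least $\nu$. For well chosen primes, global duality shows that $D_\infty$ vanishes to order at most $\nu$. This leaves no room for a further factor of $D_\infty$.

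Several ingredients are borrowed. The lower bound for the order of vanishing is a standard argument for Mazur--Tate elements, as in Darmon \cite{Da}. The upper bound is a non-vanishing statement for algebraic Kurihara numbers \cite{Ku}, and the primes are chosen as in Mazur--Rubin \cite{MR}. Limits over auxiliary primes come from Taylor--Wiles patching and were applied to Euler systems by Sweeting \cite{Sw}; compare also \cite{KN}. The congruence used in Theorem \ref{thm2} is that of Greenberg--Vatsal \cite{GV}.

The closest earlier way of getting upper bounds from congruences is that of Urban \cite{Ur}, applied to anticyclotomic characters of CM fields by Lee \cite{Le}. It builds an Euler system from the finer structure of the congruences, whereas we use only their consequence \eqref{rib}. Sakamoto and Kurihara \cite{SK} prove that Euler systems of positive rank are rigid. A tame system is an Euler system of rank zero, and by itself it bounds nothing (Remark \ref{fake}). We know of no earlier general implication from lower bounds to upper bounds.

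Conditions (i)--(iii) of $\Hyp$ are of the kind imposed in \cite{MR}. Condition (iv) asks for a non-cyclotomic direction in the family, and it fails for the purely cyclotomic deformation of a fixed representation. It is not needed for Theorem \ref{thm2}. Section \ref{secex} verifies $\Hyp$ for characters, elliptic curves and Hida families. We stress that Theorem \ref{thm1} is an implication: we do not establish \eqref{rib} for any new family here.

\section{Notation and Preliminaries}
We write $v(\cdot)$ for the $p$-adic valuation on $\mathbb{C}_p$, $\Frob_{\fl}$ for an arithmetic Frobenius, and $\omega$ for the mod $p$ cyclotomic character. Linear duals are denoted by $*$ and Pontryagin duals by $\vee$. We put $\ord_{\fq}(0)=\infty$.

\subsection{Selmer complexes}\label{secsc}
For each finite $w\in S$ we fix an $R$-direct summand $\T_w^+\subset\T$ which is stable under $G_{F_w}$, and which is unramified if $w\nmid p$. We assume that
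\begin{equation}\label{bal}
\sum_{w\mid p}[F_w:\Qp]\rank\T_w^+=\sum_{w\mid\infty}\rank\T^{G_{F_w}}.
\end{equation}
Let $R'$ be a finite local $R[G(\fn)]$-algebra. Put $M=\T\otimes_RR'$ and $M_w^+=\T_w^+\otimes_RR'$, where $G_F$ acts on $R'$ by the inverse of the tautological character. Let $U_w^+(M)$ be $\RG(F_w,M_w^+)$ if $w\mid p$, and $\RG(F_w^{\ur}/F_w,M_w^+)$ otherwise. Let $U_w^-(M)$ be the cone of $U_w^+(M)\to\RG(F_w,M)$. The Selmer complex is defined by the exact triangle
\begin{equation}\label{tri1}
C_{\fn}(M)\to\RG(G_{F,S\cup\fn},M)\to\textstyle\bigoplus_wU_w^-(M),
\end{equation}
where $w$ runs over the finite places in $S$. We write $C=C_{(1)}$. There is also an exact triangle
\begin{equation}\label{tri2}
\RG_c(G_{F,S},M)\to C(M)\to\textstyle\bigoplus_wU_w^+(M),
\end{equation}
and for finite $M$ Poitou--Tate duality identifies $H^i_c(G_{F,S},M)^\vee$ with $H^{3-i}(G_{F,S},M^\vee(1))$. For $\fl\nmid\fn$ outside $S$ we have the localisation triangle
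\begin{equation}\label{tri3}
C_{\fn}(M)\to C_{\fn\fl}(M)\to\bigl[M(-1)\xrightarrow{1-\Frob_{\fl}}M(-1)\bigr].
\end{equation}
The last complex is in degrees $1$ and $2$. Its cohomology groups are $H^1_s(F_{\fl},M)=H^1(F_{\fl},M)/H^1_{\ur}(F_{\fl},M)$ and $H^2(F_{\fl},M)$. Its determinant is the Euler factor $P_{\fl}\in R'$. All these complexes are perfect and commute with derived base change in $R'$. For these facts see \cite[Chapters 4--7]{Ne} and \cite[\S1.6]{FK}.

\begin{lemma}\label{square}
Assume $\Hyp$(i). Then $C_{\fn}(M)$ is represented by a square matrix, in degrees $1$ and $2$. The determinants $D_{\fn}$ obtained for $R'=R[G(\fn)]$ form a tame system.
\end{lemma}
\begin{proof}
Since $H^0(F,\Tb)=H^0(F,\Tb^*(1))=0$, the three triangles show that $C_{\fn}(\Tb)$ has cohomology only in degrees $1$ and $2$. Its Euler characteristic is zero by \eqref{bal} and Tate's formulae. So a minimal free complex representing $C_{\fn}(M)$ has the required form. By \eqref{tri3}, $C_{\fn\fl}(M)$ is represented by a block triangular matrix whose diagonal blocks have determinants $D_{\fn}$ and $P_{\fl}$.
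\end{proof}

The image of $D_{\fn}$ in $R'$ generates the Fitting ideal of $H^2(C_{\fn}(M))$. We put $X=H^2(C(\T))$. By \eqref{tri2}, $X$ is an extension of $\bigoplus_wH^2(U_w^+(\T))$ by the Pontryagin dual of the Selmer group of $\T^\vee(1)$ for the orthogonal local conditions. We define $\Sel_{\fn}(\kappa,\chi)$ to be $H^1$ of the specialisation of $C_{\fn}$ at $(\kappa,\chi)$. It surjects onto the usual Greenberg Selmer group with no condition at $\fn$, so a non-zero class in the latter is enough for \eqref{rib}.

\begin{remark}\label{fake}
Fix a Frobenius element in $G_F$ for each $\fl\notin S$, and use it to define $P_{\fl}\in R[G(\fn)]$ even when $\fl\mid\fn$. Then $\prod_{\fl\mid\fn}P_{\fl}$ is a tame system with $L=1$. Thus some input such as \eqref{rib} is indispensable.
\end{remark}

\subsection{Exceptional primes}\label{secexc}
A prime $\fp$ of $R$, with residue field $k(\fp)$, is \emph{exceptional} if for some $w$
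$$
H^0(U_w^-(\T)\otimes^{\mathbf L}_Rk(\fp))\neq0\quad\text{or}\quad H^2(U_w^+(\T)\otimes^{\mathbf L}_Rk(\fp))\neq0 .
$$
A map from $R$ to a domain is exceptional if its kernel is. The complexes $U_w^{\pm}(\T)$ are represented by free modules in degrees $0,1,2$, so the exceptional primes form a closed set. Put $V=\T\otimes k(\fp)$. For $w\mid p$ the condition says that $V/V_w^+$ or $(V_w^+)^*(1)$ has non-zero $G_{F_w}$-invariants. For $w\nmid p$ it says the same of $V^{I_w}/V_w^+$.

Suppose for instance that $R=\cO[[\Gamma]]$, where $\Gamma$ is the Galois group of a $\Zp^d$-extension containing the cyclotomic one. Suppose that $\T=T\otimes R$ with local conditions coming from $T$, and that $T_w^+=T^{I_w}$ for $w\nmid p$. If the decomposition groups in $\Gamma$ above $p$ have rank at least two, then no height one prime is exceptional. Indeed, invariants at $w\mid p$ make two independent elements of $\Gamma$ integral over $\cO$ in $R/\fp$. At $w\nmid p$ we have $V^{I_w}=V_w^+$ unless $\fp=(\varpi)$, and in that case the eigenvalues of Frobenius are transcendental over $k$.

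\subsection{Orders of vanishing}
Let $B$ be a ring, and let $\mathcal B$ be either $B[[x_1,\dots,x_\nu]]$, or the group ring over $B$ of a product of cyclic groups $\langle s_1\rangle\times\dots\times\langle s_\nu\rangle$, with $x_i=s_i-1$. Let $e_i$ be the $B$-algebra endomorphism which sets $x_i=0$. For an ideal $J$ of $B$ put $\fa=(J,x_1,\dots,x_\nu)$.

\begin{lemma}\label{order}
Suppose given $H_I\in\mathcal B$ for each $I\subset\{1,\dots,\nu\}$, with $e_iH_I\in\fa H_{I\setminus\{i\}}$ for all $i\in I$. Then $H_I\in\fa^{|I|}$.
\end{lemma}
\begin{proof}
By induction on $|I|$ we have $e_iH_I\in\fa^{|I|}$ for $i\in I$. The $e_i$ commute and preserve $\fa$, so $H_I\equiv\prod_{i\in I}(1-e_i)H_I$ modulo $\fa^{|I|}$. The right hand side is divisible by $\prod_{i\in I}x_i$.
\end{proof}

\subsection{Examples}\label{secex}
Let $\Gamma$ be the Galois group of a $\Zp^d$-extension $F_\infty/F$. The images of $G_{\Fk}$ and $G_{F(\mu_{p^\infty})}$ in $\Gamma$ have the same rank, because $G_F$ acts on their quotient both trivially and by the cyclotomic character.

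\begin{example}\label{exchar}
Suppose that $d\geq3$. Let $\T=\cO[[\Gamma]](\vartheta)$, where $\vartheta\neq1,\omega$ has order prime to $p$, and take $\tau=1$. The group $\Gal(\Omega/F)$ has a normal pro-$p$ subgroup $\Pi$ of index prime to $p$. It is filtered by abelian groups on which $G_F$ acts trivially or by the cyclotomic character. The groups in (ii) consist of equivariant homomorphisms on $\Pi$, so they vanish. For (iv), the image of $G_{\Fk}\cap\ker\vartheta$ in $\Gamma$ has rank at least two. The elements $1-\gamma$ with $\gamma\neq1$ are squarefree, and they are coprime for independent $\gamma$. Hence $\Hyp$ holds.
\end{example}

\begin{example}
Suppose that $p\geq5$, that $\T$ has rank two, and that the Galois image contains $\SL_2(\Zp)$. This group is perfect and $\Fk/F$ is metabelian, so it lies in the image of $G_{\Fk}$. The central element $-1$ gives (ii), and $\tau=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ gives (iii). Condition (iv) holds in the following two cases.

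If $\T=T_pE\otimes\cO[[\Gamma]]$ for an elliptic curve $E$, and $F_\infty$ is not the cyclotomic $\Zp$-extension, use the determinants $1-u\gamma+\gamma^2$. Here $\gamma\neq1$ is fixed close to $1$, and $u\neq2$ varies close to $2$ in $\Zp$. If $\T$ is a Hida family whose image contains the perfect group $\SL_2(\Zp[[t_1]])$, use $\tau'=\left(\begin{smallmatrix}1&1\\b&1+b\end{smallmatrix}\right)$ with $b=t_1^n-p^{n+1}$, for which $\det(1-\tau')=-b$.
\end{example}

\section{Construction of the auxiliary primes}
In this section we assume $\Hyp$(i)--(iii). A \emph{tame extension} at $\fl\notin S$ is a cyclic $p$-extension of $F$ which is totally ramified at $\fl$ and unramified elsewhere. If it has degree $p^m$, then $\mathrm N\fl\equiv1$ modulo $p^m$. Tame extensions at distinct primes are linearly disjoint.

\begin{lemma}\label{tame}
Let $g\in G_{\Fk}$ and $m\geq1$. There are infinitely many primes $\fl$ which admit a tame extension of degree $p^m$ and have a Frobenius in a given neighbourhood of $g$ in $G_{F,S}$.
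\end{lemma}
\begin{proof}
Let $S'$ be a finite set of primes generating the class group, and let $U$ be the group of $S'$-units. By the Chebotarev theorem we may take $\fl\notin S\cup S'$ to have the required Frobenius and to split completely in $F(\mu_{p^m},U^{1/p^m})$. The ray class group modulo $\fl$, divided by the classes of $S'$, is $(\cO_F/\fl)^\times/U$. This has a cyclic quotient of order $p^m$, onto which inertia at $\fl$ surjects.
\end{proof}

Fix a non-exceptional local homomorphism $\kappa:R\to A$. Here $A$ is either a discrete valuation ring, finite over $R$, with uniformiser $\lambda$, or else $A=k$. In the second case we put $\lambda=0$ and $\lambda^0=1$. Let $T=\T\otimes_RA$ and $V=T\otimes_A\mathrm{Frac}(A)$. Cohomology with coefficients in $V$ means that of $T$ tensored with $\mathrm{Frac}(A)$. For $\sigma\in G_\Omega$, evaluation of cocycles at $\tau\sigma$ gives maps
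$$
H^1(G_{F,S},T)\to T/(\tau-1)T\cong A,\qquad H^1(G_{F,S},T^*(1))\to T^*/(\tau-1)T^*\cong A .
$$

\begin{lemma}\label{cheb}
Let $z_1,\dots,z_\nu\in H^1(G_{F,S},T)$ and $z_1^*,\dots,z_\nu^*\in H^1(G_{F,S},T^*(1))$ be two linearly independent families. There are $\sigma_1,\dots,\sigma_\nu\in G_\Omega$ such that the matrices $(z_j(\tau\sigma_i))$ and $(z_j^*(\tau\sigma_i))$ both have non-zero determinant.
\end{lemma}
\begin{proof}
By (ii) and d\'evissage, $H^1(\Gal(\Omega/F),T)=0$. So a non-zero class $z\in H^1(G_{F,S},V)$ restricts to a non-zero equivariant homomorphism $G_\Omega\to V$. Its image spans $V$, which is irreducible by (i). We have $z(\tau\sigma)=z(\tau)+z(\sigma)$ in $V/(\tau-1)V$. Hence the set of $\sigma$ with $z(\tau\sigma)=0$ is empty or a coset of a closed subgroup of index at least $p$. The same holds for a non-zero class $z^*$ in $H^1(G_{F,S},V^*(1))$. Since $p\geq3$, some $\sigma$ avoids both sets. Now choose the $\sigma_i$ in turn, taking for $z$ and $z^*$ non-zero combinations of the given classes killed by all the previous evaluations.
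\end{proof}

\begin{prop}\label{kurihara}
There are integers $\nu,c\geq0$, with $c=0$ if $A=k$, and elements $\sigma_1,\dots,\sigma_\nu\in G_\Omega$, with the following property for each $n\geq1$. Let $\fl_1,\dots,\fl_\nu$ be distinct primes having tame extensions of degree $p^m$, with Galois groups $\langle s_i\rangle$, and put $\fn=\fl_1\cdots\fl_\nu$. If $m$ is large enough and each $\Frob_{\fl_i}$ is close enough to $\tau\sigma_i$, in terms of $n$, then the image of $D_{\fn}$ under
$$
R[G(\fn)]\to R[\langle s_1\rangle\times\dots\times\langle s_\nu\rangle]\to(A/\lambda^n)[x]/(x^{\nu+1}),\qquad s_i\mapsto1+x,
$$
divides $\lambda^cx^\nu$.
\end{prop}
\begin{proof}
Let $\nu$ be the common rank of $H^1(C(T))$ and $H^2(C(T))$. Since $\kappa$ is not exceptional, \eqref{tri1} and \eqref{tri2} show that $H^1(C(V))\to H^1(G_{F,S},V)$ is injective and $H^2_c(G_{F,S},V)\to H^2(C(V))$ is surjective. Choose independent classes $z_1,\dots,z_\nu\in H^1(C(T))$ and a surjection $\phi=(\phi_j):H^2(C(T))\to A^\nu$. We have $H^3_c(G_{F,S},T)=0$, so duality gives
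$$
\Hom_A(H^2_c(G_{F,S},T),A)=H^1(G_{F,S},T^*(1)).
$$
Thus the $\phi_j$ define independent classes $z_j^*$. Take $\sigma_i$ as in Lemma \ref{cheb}. Choose $b\geq0$ such that $\lambda^b$ kills $\ker\phi$ and is divisible by both determinants. If $A=k$ we take $b=0$.

Put $M=T/\lambda^nT$. We may assume that $\Frob_{\fl_i}$ acts as $\tau$ on $M$ and $M^*(1)$, and that the $z_j$ and $z_j^*$ have the same values modulo $\lambda^n$ at $\Frob_{\fl_i}$ and at $\tau\sigma_i$. By \eqref{tri3} there is an exact sequence
$$
\bigoplus_iH^1_s(F_{\fl_i},M)\xrightarrow{\partial}H^2(C(M))\to H^2(C_{\fn}(M))\xrightarrow{\mathrm{loc}}Z\to0,
$$
where $Z=\bigoplus_iH^2(F_{\fl_i},M)\cong(A/\lambda^n)^\nu$ and $H^2(C(M))=H^2(C(T))/\lambda^n$. Up to sign, $\phi_j\circ\partial$ is the sum of the local pairings with $z_j^*$. The group $H^1_s(F_{\fl_i},M)$ is dual to $H^1_{\ur}(F_{\fl_i},M^*(1))\cong A/\lambda^n$, so $\phi\circ\partial$ has matrix $(z_j^*(\tau\sigma_i))$ in a suitable basis. Therefore $\ker(\mathrm{loc})=\mathrm{coker}(\partial)$ is killed by $\lambda^{2b}$.

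Let $Y$ be $H^2$ of the complex $C_{\fn}$ with coefficients in $(A/\lambda^n)[x]/(x^{\nu+1})$. Then $Y/xY=H^2(C_{\fn}(M))$. If $\nu\geq1$, then $xY/x^2Y$ is the cokernel of the Bockstein map
$$
\beta:H^1(C_{\fn}(M))\to H^2(C_{\fn}(M))
$$
attached to the coefficients modulo $x^2$. Up to sign, $\mathrm{loc}\circ\beta$ is localisation followed by cup product with the character $G(\fn)\to\Z/p^m$ sending every $s_i$ to $1$.

This cup product is an isomorphism $H^1_{\ur}(F_{\fl_i},M)\to H^2(F_{\fl_i},M)$. Indeed, neither group changes if $M$ is replaced by its trivial quotient $M/(\tau-1)M$. For trivial coefficients the claim follows from local class field theory, since $\mu_{p^m}\subset F_{\fl_i}$ and the character is surjective on inertia. So $\mathrm{loc}\circ\beta$ is given on the $z_j$ by the matrix $(z_j(\tau\sigma_i))$, and its cokernel is killed by $\lambda^b$. It follows that $\lambda^{3b}$ kills $xY/x^2Y$, and hence $x^jY/x^{j+1}Y$ for all $j\geq1$.

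The module $Y$ is generated by $r=\nu+\dim_kH^2(C(\Tb))$ elements. So the kernel $Y'$ of $Y\to Z$ has length at most $c=3br(\nu+1)$, and its Fitting ideal contains $\lambda^c$. The Fitting ideal of $Z$ is $(x^\nu)$. Their product is contained in the Fitting ideal of $Y$, which is generated by the image of $D_{\fn}$.
\end{proof}

\section{Specialisations of power series}
Ribet's implication concerns only characters of finite order in the tame variables. In this section we show that these suffice to detect the prime factors we need. A \emph{torsion point} is a tuple whose coordinates have the form $\zeta-1$ with $\zeta\in\mu_{p^\infty}$. We let $\cO'$ denote a complete discrete valuation ring in $\mathbb{C}_p$ containing $\cO$, with uniformiser $\pi$.

The \emph{Gauss valuation} of a power series on a closed disc is the least valuation that it takes there. By the theory of Newton polygons, if the valuation at the centre is larger than this, then the series has a zero in the disc.

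\begin{lemma}\label{small}
Let $\rho\in\cO'[[z_1,\dots,z_s]]$ with $\pi\nmid\rho$, and let $\epsilon>0$. There is a torsion point $z$ with $v(\rho(z))<\epsilon$.
\end{lemma}
\begin{proof}
For rapidly increasing powers $a_1,\dots,a_s$ of $p$, the reduction of $\rho$ has a unique monomial of least weight when $z_i$ has weight $a_i$. So the series in $u$ obtained by putting $z_i=(1+u)^{a_i}-1$ is not divisible by $\pi$. It is a unit times a distinguished polynomial, and we take $u=\zeta-1$ with $\zeta$ of large order.
\end{proof}

\begin{lemma}\label{hurwitz}
Let $\cO'$ be finite over $\cO$. Suppose that $\theta_m\to\theta\neq0$ and $E_m\to E$ in $\cO'[[t_1,\dots,t_d]]$ along a filter, and that every zero of $\theta_m$ is a zero of $E_m$. Then every zero of $\theta$ is a zero of $E$.
\end{lemma}
\begin{proof}
Let $\theta(t)=0$. Choose $u\in\cO^d$ such that $\theta(t+su)$ is a non-zero series in $s$, and let $N>0$. On the disc $v(s)\geq N$ the convergence is uniform. So $\theta_m$ eventually has the same Gauss valuation there as $\theta$, while $\theta_m(t)\to0$. Hence $\theta_m$, and with it $E_m$, eventually has a zero in the disc. This gives $v(E(t))\geq N$, and $N$ was arbitrary.
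\end{proof}

Let $B=R[[y_1,\dots,y_s]]$. For $h\in B[[x_1,\dots,x_\nu]]$ write $h^0\in B$ for its value at $x=0$.

\begin{prop}\label{dense}
Let $\theta,E\in B[[x_1,\dots,x_\nu]]$ with $\varpi\nmid\theta^0$. Suppose that, at each torsion point $(y,x)$ where $\theta(\cdot,y,x)$ is not identically zero, every zero of $\theta(\cdot,y,x)$ is a zero of $E(\cdot,y,x)$. Let $h$ be a prime factor of $\theta$ such that $h^0$ has a non-unit divisor whose value at $y=0$ is not divisible by $\varpi$. Then $h$ divides $E$.
\end{prop}
\begin{proof}
Suppose that $h$ and $E$ are coprime. We first specialise $x$ so that they stay coprime. The ideal $(h,E)$ has finitely many minimal primes, all of height two. None of them is $(\varpi,x_1)$, since $\varpi\nmid h^0$. So each of them contains the minimal polynomial in $x_1$ of $\zeta-1$ for roots of unity $\zeta$ of at most one order. For $\zeta$ of any other order, putting $x_1=\zeta-1$ leaves an ideal of height at least two. Repeating this, we obtain a torsion point $x$ at which $h$ and $E$ become coprime in $B'=\cO'[[t,y]]$, for some $\cO'$ finite over $\cO$. We keep the same names for the specialised series. Modulo $\pi$ we have $h\equiv h^0$ and $\theta\equiv\theta^0$.

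By assumption the non-zero series $h$ modulo $\pi$ has a prime factor which remains non-zero at $y=0$. After an automorphism of $\cO'[[t]]$, we may take this factor to be the reduction of a distinguished polynomial $q\in\cO'[[z]][t_1]$, where $z=(t_2,\dots,t_d,y)$. Put $\fp=(\pi,q)$, a prime of height two. We can write
$$
h=q^ea+\pi r,\qquad e\geq1,\quad a\notin\fp .
$$
Since $h$ and $E$ are coprime, they generate an ideal of finite colength in $B'_{\fp}$. Thus $\pi^Nb\in(h,E)$ for some $N\geq0$ and $b\notin\fp$.

Let $\rho_1\in\cO'[[z]]$ be the norm of $ab$ from $B'/(q)$. It is not divisible by $\pi$, because $B'/\fp$ is a domain. Let $\rho_2\in\cO'[[y]]$ be a coefficient of $\theta$, as a series in $t$, which is not divisible by $\pi$. Choose $\epsilon>0$ with $(e\deg q+1)\epsilon<v(\pi)$. By Lemma \ref{small} there is a torsion point $z$ with $v(\rho_1\rho_2(z))<\epsilon$. We specialise at $z$, leaving the single variable $t_1$.

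Let $\alpha$ be a root of $q$. Then $a(\alpha)$ and $b(\alpha)$ have valuation less than $\epsilon$. On the disc $v(t_1-\alpha)\geq\epsilon$, the Gauss valuation of $q^ea$ is at most $(e\deg q+1)\epsilon$. So that of $h$ is less than $v(\pi)$, while $v(h(\alpha))\geq v(\pi)$. Hence $h$ has a zero $\alpha'$ in the disc. We have $v(b(\alpha')-b(\alpha))\geq\epsilon$, so $b(\alpha')\neq0$ and therefore $E(\alpha')\neq0$. But $\theta(\alpha')=0$ and $\rho_2(z)\neq0$, contrary to the hypothesis.
\end{proof}

\section{Bounding Selmer groups}

\subsection{Passing to the limit}
Fix a non-principal ultrafilter on the positive integers. A \emph{frame} of length $s$ consists, for each $m\geq1$, of $s$ distinct primes outside $S$, a tame extension of degree $p^m$ at each of them, and generators of the Galois groups. Let $\fn_m$ be the product of the primes. The generators give a map
$$
R[G(\fn_m)]\to R[[y_1,\dots,y_s]]\big/\bigl((1+y_j)^{p^m}-1\bigr)_j .
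$$
The ring $R[[y_1,\dots,y_s]]$ is compact and these ideals tend to zero. So $L_{\fn_m}$, $D_{\fn_m}$ and the Euler factors at the $s$ primes have limits $L_\infty$, $D_\infty$ and $P_1,\dots,P_s$ along the ultrafilter. Here $P_j$ does not involve $y_j$.

The norm relations pass to the limit. Setting $y_j=0$ turns $L_\infty$ into a unit times $P_j$ times the element $L_\infty$ of the frame with its $j$-th member removed. The same holds for $D_\infty$. If the Frobenius elements of the $j$-th primes tend to $g\in G_{\Fk}$, then $P_j(0)=\det(1-g\mid\T)$.

\subsection{Proof of Theorem \ref{thm1}}
We may assume that $L\neq0$. Call a frame \emph{admissible} if $P_j(0)\notin\fq$ for all $j$. Its element $L_\infty$ is then non-zero.

\emph{Step 1: choice of the frame.} Choose an admissible frame, with variables $y$, for which $\mu=\ord_{\varpi}L_\infty$ is as small as possible. If $\varpi\nmid L$ take the empty frame. Put $B=R[[y]]$, write $L_y\in B$ for the limit attached to this frame, and let $a\in R\setminus\fq$ be the product of its Euler factors at $y=0$. Thus $L_y(0)$ is a unit times $aL$.

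The exceptional primes and the primes containing $a$ form a proper closed subset of $\mathrm{Spec}(R/\fq)$. So there is a prime outside this subset with one-dimensional quotient. Normalising the quotient gives a non-exceptional map $\kappa:R\to A$ to a discrete valuation ring, with $\kappa(\fq)=0$ and $\kappa(a)\neq0$. Take $\nu$, $c$ and $\sigma_i$ from Proposition \ref{kurihara}. Choose $n$ with
\begin{equation}\label{choicen}
\kappa(a)\lambda^c\neq0\quad\text{in }A/\lambda^n ,
\end{equation}
and let $J$ be the kernel of $R\to A/\lambda^n$.

We have $\det(1-\tau\mid\T)=0$. By $\Hyp$(iv) we can choose $\tau_1,\dots,\tau_\nu\in G_{\Fk}$ in turn, so close to $\tau$ that Proposition \ref{kurihara} applies near $\tau_i\sigma_i$, and with the following properties. The elements $Q_i=\det(1-\tau_i\mid\T)$ lie in $J$ but not in $\fq$, and they are squarefree, pairwise coprime and coprime to $\varpi faL$.

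By Lemma \ref{tame} we can enlarge our frame by $\nu$ sequences of primes whose Frobenius elements tend to the $\tau_i\sigma_i$. Call the new variables $x_1,\dots,x_\nu$. From now on $L_\infty,D_\infty\in B[[x]]$ refer to the enlarged frame, and $P_1,\dots,P_\nu$ are the new Euler factors. The value of $P_i$ at $x=y=0$ is $Q_i$.

The enlarged frame is admissible, so $\theta=\varpi^{-\mu}L_\infty$ lies in $B[[x]]$. Up to a unit,
\begin{equation}\label{theta0}
\theta^0=\varpi^{-\mu}L_y\cdot P,\qquad\text{where }P=P_1^0\cdots P_\nu^0 .
\end{equation}
The element $P\in B$ is squarefree and coprime to $\varpi fL_y$, because this holds at $y=0$. In particular $\varpi\nmid\theta^0$.

A torsion point $(y,x)$ defines a character of $G(\fn_m)$ for all large $m$. At this character, $fD_{\fn_m}$ vanishes at every zero of $L_{\fn_m}$, by \eqref{rib}. By Lemma \ref{hurwitz}, the pair $\theta$ and $E=fD_\infty$ satisfies the hypothesis of Proposition \ref{dense}.

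\emph{Step 2: a common factor.} Write $\theta=H\theta'$, where $H$ collects the prime factors $h$ of $\theta$ for which $h^0$ is not coprime to $P$. Let $h$ be one of these, and let $q$ be a prime of $B$ dividing both $h^0$ and $P$. By \eqref{theta0} we have $q^2\nmid\theta^0$, so $h^2\nmid\theta$. Also $h\nmid f$, since $q\nmid f$. The value of $q$ at $y=0$ divides $Q_1\cdots Q_\nu$, so it is not divisible by $\varpi$. Proposition \ref{dense} now shows that $h$ divides $D_\infty$. Since $H$ is squarefree,
$$
D_\infty=gH\qquad\text{for some }g\in B[[x]].
$$

\emph{Step 3: the factor $H$ vanishes to order $\nu$.} Put $\fa=(J,y,x)$, so that $P_i\in\fa$. For $I\subset\{1,\dots,\nu\}$, let $|_I$ denote the operation of setting $x_i=0$ for all $i\notin I$, and put $P_I=\prod_{i\notin I}P_i|_I$. By the norm relations $P_I$ divides $\theta|_I$. It is coprime to $\theta'|_I$, since a common prime factor would give a common non-unit factor of $P$ and $(\theta')^0$. So $H_I=H|_I/P_I$ lies in $B[[x]]$. For $i\in I$ we have
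$$
e_iH_I=P_i|_{I\setminus\{i\}}\cdot H_{I\setminus\{i\}} .
$$
By Lemma \ref{order}, $H\in\fa^\nu$.

\emph{Step 4: conclusion.} Suppose that $g\in\fa$. Then $D_\infty\in\fa^{\nu+1}$, so $D_\infty$ is killed by the map
$$
B[[x]]\to(A/\lambda^n)[x]/(x^{\nu+1}),\qquad y_j\mapsto0,\quad x_i\mapsto x .
$$
By the norm relations, its image is a unit times a product of two factors. The first comes from the Euler factors of the original frame and has constant term $\kappa(a)$. The second is the image of the determinant attached to the new primes alone, and it divides $\lambda^cx^\nu$ by Proposition \ref{kurihara}. Hence $\kappa(a)\lambda^cx^\nu=0$, contradicting \eqref{choicen}.

So $g\notin\fa$. Writing $g(0)$ for the value at $x=y=0$, we get $g(0)\notin\fq$. Up to units, $D_\infty(0)=aQ_1\cdots Q_\nu D$ and $L_\infty(0)=aQ_1\cdots Q_\nu L$. Therefore
$$
\ord_{\fq}D=\ord_{\fq}H(0)\leq\ord_{\fq}L .
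$$

Finally suppose that $\varpi\nmid L$ and $f\notin\fq$. Then $B=R$ and $\theta=L_\infty$, and Proposition \ref{dense} applies to every prime factor of $\theta$. So each prime factor of $\theta'$ divides $fgH$. It does not divide $H$, so it divides $fg$. Hence $\theta'(0)\notin\fq$ and $\ord_{\fq}L=\ord_{\fq}H(0)$. \qed

\begin{proof}[Proof of Corollary \ref{cor1}]
If $D(\kappa)=0$, then $D$ lies in a height one prime $\fq\subset\ker\kappa$. This prime is not exceptional, so $L\in\fq$ and $L(\kappa)=0$.
\end{proof}

\subsection{Lower bounds over extensions of degree $p$}
Call $\fl\notin S$ a \emph{$\tau$-prime} if some Frobenius at $\fl$ acts as $\tau$ on $\Tb$. In the next theorem $L_{\fn}$ need only be given for products of $\tau$-primes. It may have coefficients in the completion $\cW$ of the maximal unramified extension of $\cO$.

\begin{theorem}\label{thm2}
Assume $\Hyp$(i)--(iii), that the maximal ideal of $R$ is not exceptional, and that $D\neq0$. Let $(L_{\fn})$ be a tame system such that $L$ divides $D$, and assume that $\varpi$ divides neither $L$ nor any $P_{\fl}\in R$. Suppose that for every cyclic extension $F'/F$ of degree $p$ whose conductor $\fn$ is a product of $\tau$-primes,
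$$
\prod_\chi L_{\fn}(\chi)\quad\text{divides}\quad\prod_\chi D_{\fn}(\chi)\quad\text{after inverting }p,
$$
where $\chi$ runs over the characters of $\Gal(F'/F)$. Then $(L)=(D)$.
\end{theorem}
\begin{proof}
Write $D=gL$ and $g=\varpi^\mu g_1$ with $\varpi\nmid g_1$. Suppose that $g$ is not a unit. Let $\pi$ be a uniformiser of the ring of integers of $\cW[1/p](\mu_p)$. By Lemma \ref{small} there is a point $\kappa$ with $v(g_1(\kappa))<v(\pi)$. Let $J$ be the open ideal of elements $r$ with $v(r(\kappa))\geq v(p)$.

Apply Proposition \ref{kurihara} to $R\to k$. We have $\nu\geq1$, since $D$ is not a unit. By Lemma \ref{tame} we can choose $\tau$-primes $\fl_i$ as in the proposition, with $P_{\fl_i}\in J$. By Lemma \ref{order}, the images of $L_{\fn}$ and $D_{\fn}$ in the group ring of $\prod_i\langle s_i\rangle$ lie in $\fa^\nu$, where $\fa=(J,x_1,\dots,x_\nu)$. Write
$$
D_{\fn}\equiv\sum_{|\alpha|=\nu}c_\alpha x^\alpha\pmod{J\fa^{\nu-1}} .
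$$
The proposition says that $\sum c_\alpha$ is a unit.

For $\zeta\in\mu_p$ consider the character $\chi$ sending every $s_i$ to $\zeta$. These are the characters of a cyclic extension of degree $p$ and conductor $\fn$. For $\zeta\neq1$ we have $v(\zeta-1)<v(p)$, and so
\begin{equation}\label{vals}
v(D_{\fn}(\kappa,\chi))=\nu\,v(\zeta-1)\leq v(L_{\fn}(\kappa,\chi)).
\end{equation}
Modulo $\pi$ and up to units, $L_{\fn}(\chi)\equiv L\prod_iP_{\fl_i}\not\equiv0$ and $D_{\fn}(\chi)\equiv D\prod_iP_{\fl_i}$. The hypothesis therefore shows that
$$
u=g_1\prod_{\chi\neq1}D_{\fn}(\chi)/L_{\fn}(\chi)
$$
is an integral power series, congruent to a unit times $g_1g^{p-1}$ modulo $\pi$. Since $v(g(\kappa))>0$ and $v(\pi)>v(g_1(\kappa))$, we get $v(u(\kappa))>v(g_1(\kappa))$. This contradicts \eqref{vals}.
\end{proof}

\section{Application to CM fields}
We keep the notation of Theorem \ref{thmCM}, and take $\cO$ sufficiently large. Let $K_\infty$ be the composite of the cyclotomic $\Zp$-extension and the anticyclotomic $\Zp^{[F:\Q]}$-extension of $K$. Put $\Gamma=\Gal(K_\infty/K)$ and $R=\cO[[\Gamma]]$, and let $\Psi:G_K\to R^\times$ be $\psi$ times the tautological character. Let $X_\Sigma^\psi$ be the $\psi$-part of the Galois group of the maximal abelian $p$-extension of $K_\infty\overline{\Q}^{\ker\psi}$ unramified outside $\Sigma$. Let $S$ consist of the places of $F$ above $p\infty$ and those where $K/F$ or $\psi$ ramifies. We use the following results.

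\begin{enumerate}
\item[(a)] (Katz \cite{Ka}, Hida--Tilouine \cite[Theorem II]{HT1}.) Let $\fn$ be a squarefree product of primes outside $S$ which are inert in $K$. The Katz measure of tame level $\fn\cdot\mathrm{cond}(\psi)$ gives $L_{\fn}\in\cW[[\Gamma]][G(\fn)]$. With the geometric normalisation of class field theory, these elements satisfy the relations of a tame system for $\T=\mathrm{Ind}_K^FR(\Psi^{-1})(1)$.

Let $\mathcal X$ be the Zariski dense semigroup of $\cO$-valued characters $\eta$ of $\Gamma$ attached to everywhere unramified Hecke characters of infinity type $j\Sigma+e(1-c)$, with $j\geq1$ and all $e_\sigma\geq0$. For $\eta\in\mathcal X$,
$$
L_{\fn}(\eta,\chi)=a(\chi)\,b(\eta)\prod_\sigma(j+e_\sigma-1)!\cdot\mathcal E_p(\psi\chi\eta)\,L^{(\fn)}(\psi\chi\eta,0).
$$
Here $a(\chi)\neq0$, the period factor $b:\mathcal X\to\mathbb C_p^\times$ is multiplicative, and $\mathcal E_p$ is a product of Euler factors above $p$ of the character and its dual. We have identified $\mathbb C$ with $\mathbb C_p$.
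\item[(b)] (Hida--Tilouine \cite[Theorem 1.2.2]{HT2}.) The module $X_\Sigma^\psi$ is torsion.
\item[(c)] (Burungale--Hsieh \cite{BH}.) If $p\nmid\mathrm{disc}(F)$, then $\varpi\nmid L$.
\item[(d)] (Hsieh \cite[Theorem 8.16]{Hs}, completed in \cite[Theorem 1.6]{BHTY}.) Suppose that $p\nmid6h_K^-\mathrm{disc}(F)$, and that $\psi$ has order prime to $p$ and is unramified above $p$. Then $L$ divides the characteristic power series of $X_\Sigma^\psi$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thmCM}]
We apply Theorem \ref{thm2} to $\T$. For $w\mid p$ let $\T_w^+$ be the summand belonging to the prime of $\Sigma^c$ above $w$. For $w\nmid p$ let $\T_w^+=\T^{I_w}$, which is a summand because inertia acts through a group of order prime to $p$. Then \eqref{bal} holds.

The maximal ideal is not exceptional, since $\psi^{-1}\omega$ is ramified at $\Sigma$ and $\psi$ is locally non-trivial at $\Sigma^c$. By Shapiro's lemma, $X^\vee$ is therefore the group of classes in $H^1(K,R^\vee(\Psi))$ which are unramified outside $p$ and trivial at $\Sigma^c$. At $\Sigma^c$ every unramified class is trivial, again because $\psi$ is non-trivial there. By inflation and restriction, $X\cong X_\Sigma^\psi$. So $D\neq0$ by (b), $\varpi\nmid L$ by (c), and $L\mid D$ by (d). No prime splits completely in $K_\infty$, so $\varpi\nmid P_{\fl}$.

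Condition (i) of $\Hyp$ holds because $\psi\neq\psi^c$, and (ii) follows as in Example \ref{exchar}. For (iii), let $N$ be the composite of $K_\infty$ with the fields cut out by $\psi$ and $\psi^c$. Choose an element $\iota$ of an inertia group above $p$, of order prime to $p$ in the profinite sense, with cyclotomic character $-1$. It is trivial on $N$, so it is central in $\Gal(N(\mu_{p^\infty})/F)$. It acts by $-1$ on $\Gal(\Fk/F(\mu_{p^\infty}))$. Hence $N(\mu_{p^\infty})\cap\Fk=F(\mu_{p^\infty})$. So there is $\tau\in G_{\Fk}$ which agrees on $N(\mu_{p^\infty})$ with $\iota$ times a complex conjugation. It acts on $\T$ as an involution exchanging the two summands, which gives (iii). All $\tau$-primes are inert in $K$.

Now let $F'/F$ be as in Theorem \ref{thm2}, with group $G$ and conductor $\fn$. Then $K'=KF'$ is a CM field, unramified at $p$. We claim that $p\nmid h_{K'}^-$. Let $\mathcal G$ be the Galois group over $K$ of the largest unramified $p$-extension of $K'$ which is abelian over $K$. Its minus part $\mathcal G^-$ is the group of $G$-coinvariants of the minus $p$-class group of $K'$. Each non-trivial inertia subgroup of $\mathcal G$ is stable under complex conjugation, since the ramified primes are inert. It maps isomorphically onto $G$, so it lies in $\mathcal G^+$. Thus $\mathcal G^-$ is a quotient of the minus $p$-class group of $K$, and is trivial. The claim follows from Nakayama's lemma.

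So (d) applies to $K'$, the induced CM type and $\psi|_{G_{K'}}$. As above, the characteristic power series is the determinant of the Selmer complex over $K'$. Multiply both sides of this divisibility by the Euler factors above $\fn$, and project to $\cW[[\Gamma]]$. By base change and Shapiro's lemma, the algebraic side becomes $\prod_\chi D_{\fn}(\chi)$. Call the analytic side $L'$. It remains to show that $u=L'/\prod_\chi L_{\fn}(\chi)$ is a unit after inverting $p$.

In (a), the factorials, the Euler factors and the $L$-value for $K'$ are the products over $\chi$ of those for $K$. So on $\mathcal X$ the numerator of $u$ equals the denominator times a non-zero constant times a multiplicative function of $\eta$. By density, twisting by any $\eta\in\mathcal X$ multiplies $u$ by a non-zero constant. The support of the divisor of $u$ in the space of characters of $\Gamma$ is therefore stable under translation by $\mathcal X$. It is not Zariski dense, so it is empty. Theorem \ref{thm2} now gives $(L)=(D)$.
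\end{proof}

\end{document}
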